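\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linktocpage=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KI}{\mathcal{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\sVect}{\mathrm{sVect}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
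\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{Int}

\title{Serre Duality and Rozansky--Witten Topological Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct the Rozansky--Witten topological quantum field theory of
  every compact holomorphic symplectic manifold $X$. It is a symmetric
  monoidal functor, defined on all 3-dimensional cobordisms with
  $p_1$-structure, whose state spaces are the finite-dimensional
  cohomology groups predicted by Rozansky and Witten. Its partition
  function is the Le--Murakami--Ohtsuki invariant evaluated in the
  weight system of $X$; for a K3 surface this is the
  Casson--Walker--Lescop invariant.

  We then extend the theory to surfaces with boundary, so that it
  assigns the derived category of $X$ to the circle and Fourier--Mukai
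  kernels to surfaces.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The purpose of this paper is to construct the 3-dimensional
topological quantum field theory (TQFT) that Rozansky and Witten
\cite{RozW} attached, on physical grounds, to a compact holomorphic
symplectic manifold $X$. We obtain a symmetric monoidal functor in the
sense of Atiyah. Apart from the usual framing anomaly there is no
restriction on the cobordisms: they may be closed or disconnected, and
they may be glued along disconnected surfaces.

We then show that the theory extends one dimension further down, with
the derived category of coherent sheaves on $X$ as its value on the
circle. This is the structure proposed by Roberts, Sawon, and Willerton
\cite{Rob,Saw,RW}.

We start by recalling the classical field theory that is being
quantized, since it explains what the answer should look like.

\subsection{Classical Field Theories and Linearization}
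In the framework of Haugseng \cite{Hau}, a classical topological field
theory sends a closed manifold to a stack of fields and a cobordism to
a span of such stacks, or better to a Lagrangian correspondence. A
quantum theory should be obtained by linearizing these spans, a step
that is left open in \cite{Hau}. When the fields form a $\pi$-finite
space the path integral is a finite sum, as explained by Freed,
Hopkins, Lurie, and Teleman \cite{FHLT}.

The other main supply of classical theories is the AKSZ construction,
where the fields on $M$ are the derived mapping stack $\Map(M,X)$ into
a symplectic target \cite{PTVV,Cal,CHS}. Suppose $X$ is a smooth
symplectic variety. For a closed oriented surface $\Sigma$ the stack
$\Map(\Sigma,X)$ is $(-2)$-shifted symplectic, and every 3-manifold
bounding $\Sigma$ gives a Lagrangian in it. If we remember only the
parity of cohomological degrees, this looks like an ordinary phase
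space, and we expect the quantum states to be functions on a
Lagrangian. For a handlebody $H$ of genus $g$ the functions on
$\Map(H,X)$ are $H^{*}(X,\Sym(\Omega^{1}_{X}[1])^{\otimes g})$. The
symplectic form identifies this super vector space with
\[ H^{*}(X,U^{\otimes g}), \qquad
   U := \bigoplus_{k} \textstyle\bigwedge^{k}T_{X}[-k]. \]
Up to an overall parity convention, this is the state space predicted
in \cite{RozW}. The problem is to attach linear maps to cobordisms in a
way that is compatible with gluing. Since the formula depends on a
handlebody, even the action of the mapping class group is not visible
from it.

\subsection{The Rozansky--Witten TQFT}
From now on $X$ is a compact connected complex manifold of dimension
$2n>0$ with a holomorphic symplectic form $\omega$. We write $\D(X)$
for the bounded derived category of coherent sheaves, with all even
Ext classes as morphisms, and put
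$R := \bigoplus_{k}H^{2k}(X,\OO_{X})$. We write $\int \colon R \to \CC$
for a non-zero multiple of $a \mapsto \int_{X} a\wedge\omega^{n}$, which
is fixed in \S\ref{sec:serre}.

\begin{defn}
  Let $\Cob_{3}(X)$ be the category whose objects are closed oriented
  surfaces with finitely many framed points labelled by objects of
  $\D(X)$, and whose morphisms are oriented cobordisms containing
  ribbon graphs (Wilson lines) labelled by $\D(X)$. All manifolds carry
  $p_{1}$-structures, as in Chern--Simons theory \cite{BHMV}. Disjoint
  union makes this a symmetric monoidal category.
\end{defn}

The graphs and the sets of points may of course be empty. On a closed
connected 3-manifold $M$, a $p_{1}$-structure amounts to an integer
$\sigma(M)$. Our first main result is the following:

\begin{thm}\label{thm:main}
  There is a symmetric monoidal functor
  \[ Z_{X} \colon \Cob_{3}(X) \to \sVect \]
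  to finite-dimensional super vector spaces, which sends a connected
  surface of genus $g$ with positive points labelled
  $F_{1},\ldots,F_{m}$ to
  \[ H^{*}(X, U^{\otimes g}\otimes F_{1}\otimes\cdots\otimes F_{m}). \]
\end{thm}

We prove this in \S\ref{sec:tqft}. The idea is as follows. The object
$U$ is the enveloping algebra of the Lie algebra $T_{X}[-1]$ in
$\D(X)$. It has an integral $\Lambda$ and behaves like a
finite-dimensional non-semisimple Hopf algebra, so it gives surgery
invariants of 3-manifolds. Invariants of this kind normally fail to
extend to a TQFT, because a surgery curve around a Wilson line acts by
$\Lambda$, which is nilpotent and is not a projection onto the
invariants. In $\D(X)$, however, $\Lambda$ acts on an object $F$ as the
composite
\[ F \to \OO_{X}\otimes R\Gamma(X,F)[2n] \to F[2n] \]
given by Serre duality and evaluation. This is exactly the identity
needed to cut a 3-manifold along a non-separating sphere, and cutting
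along other surfaces can be reduced to that case.

\subsection{The Partition Function}
The Lie algebra $T_{X}[-1]$ defines the Rozansky--Witten weight system
$w_{X}$, which sends a trivalent graph with $2k$ vertices to a class in
$H^{2k}(X,\OO_{X})$ \cite{Kap,Kon,RW}. The partition function of the
theory is expected to come from applying $w_{X}$ to the invariant
$\Omega_{n}$ of Le, Murakami, and Ohtsuki \cite{LMO,HT}, and this is
what we find:

\begin{thm}\label{thm:lmo}
  There are units $\eta,\kappa \in R$, given in
  Definition~\ref{defn:constants}, such that for every closed connected
  3-manifold $M$
  \[ Z_{X}(M) = \int \eta^{1+b_{1}(M)}\,\kappa^{\sigma(M)}\,
     w_{X}(\Omega_{n}(M)). \]
  For a ribbon graph $\Gamma$ in $S^{3}$ with $\sigma = 0$ we have
  $Z_{X}(S^{3},\Gamma) = \int\eta\,[\Gamma]$, where $[\Gamma] \in R$ is
  the weight of the Kontsevich integral of $\Gamma$.
\end{thm}

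In particular, the Casson invariant is the partition function of a
finite-dimensional TQFT:

\begin{cor}\label{cor:casson}
  If $X$ is a K3 surface we may take $\eta = -i$. Then for every closed
  connected $M$ with $\sigma(M) = 0$ we have
  \[ Z_{X}(M) = 24\, i^{1+b_{1}(M)}\,\lambda(M), \]
  where $\lambda$ is the Casson--Walker--Lescop invariant, normalized
  as in \cite{Les}.
\end{cor}

Both statements are proved in \S\ref{sec:partition}.

\subsection{Extension to the Circle}
For finite sets $I$ and $O$, let $\Cob_{3}(I,O)$ be the category whose
objects are compact oriented surfaces with incoming boundary
$I\times S^{1}$ and outgoing boundary $O\times S^{1}$. Its morphisms are
the cobordisms with corners that are products along these circles, and
again everything has a $p_{1}$-structure. We write $*$ for the
convolution of Fourier--Mukai kernels. Our second main result, proved
in \S\ref{sec:circles}, says that $Z_{X}$ is the top part of a
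once-extended theory:

\begin{thm}\label{thm:extended}
  There are functors $K \colon \Cob_{3}(I,O) \to \D(X^{I}\times X^{O})$
  and natural isomorphisms
  \[ K(\Sigma)\boxtimes K(\Sigma') \cong K(\Sigma\amalg\Sigma'),\qquad
     K(\Sigma') * K(\Sigma) \cong K(\Sigma'\circ\Sigma), \]
  such that:
  \begin{enumerate}[(i)]
  \item These isomorphisms are associative, and compatible with each
    other and with permutations of the circles.
  \item On closed surfaces and the cobordisms between them, $K$ is
    $Z_{X}$.
  \item A connected surface of genus $g$ with non-empty boundary is
    sent to $\delta_{*}U^{\otimes g}$, where $\delta$ is the diagonal
    embedding of $X$. Thus the cylinder gives the identity functor of
    $\D(X)$ and the pair of pants gives the tensor product.
  \end{enumerate}
\end{thm}

We do not assign anything to a point, so the 2-category proposed by
Kapustin, Rozansky, and Saulina \cite{KRS} is not constructed here. We
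work with derived categories and not with their enhancements. Finally,
we make no comparison with Feynman integrals: the link with the
physical theory is through its state spaces, its Wilson lines, and
Theorem~\ref{thm:lmo}.

\subsection{Related Work}
The weight system $w_{X}$ was put in holomorphic terms by Kapranov
\cite{Kap} and Kontsevich \cite{Kon}. Roberts and Willerton \cite{RW}
recast it in the derived category and deduced a ribbon structure on
$\D(X)$, as a first step towards the extended TQFT outlined in
\cite{Rob}. Sawon \cite{Saw} proposed to obtain the theory by applying
$w_{X}$ to the modified TQFT of Murakami and Ohtsuki \cite{MO}, and
Cheptea, Habiro, and Massuyeau \cite{CHM} made the
Le--Murakami--Ohtsuki invariant functorial for homologically Lagrangian
cobordisms between connected surfaces. To our knowledge none of these
works gives a monoidal functor on all cobordisms, or gluing along
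circles.

Two-dimensional truncations have been constructed by Brunner,
Carqueville, and Roggenkamp \cite{BCR} for affine targets, and by Banks
\cite{Ban}. Banks also finds an obstruction to reaching dimension three
in a 2-category of schemes, complexes, and sheaf morphisms; for us it
is essential that the maps attached to handles may have non-zero
cohomological degree. Perturbative and deformation quantizations of the
fields are studied in \cite{CLL} and \cite{FGK}.

Our methods owe much to earlier work. Using the integral of a Hopf
algebra for surgery is due to Hennings \cite{Hen} and Lyubashenko; see
\cite{KL} for the resulting theories on connected surfaces. The graphs
with red and blue edges are adapted from \cite{DGGPR}, and the strategy
of reducing everything to surgery axioms comes from \cite{BHMV}. The
handle slide argument is that of Le, Murakami, Murakami, and Ohtsuki
\cite{LMMO}. The idea that Serre duality corresponds to an invariant
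volume for the Lie algebra $T_{X}[-1]$ is from Markarian's proof of the
Riemann--Roch theorem \cite{Mar}.

\subsection{Overview}
After fixing conventions in \S\ref{sec:background}, we describe the
Hopf algebra $U$ in \S\ref{sec:U} and relate its integral to Serre
duality in \S\ref{sec:serre}. We use the Kontsevich integral to
evaluate graphs in $S^{3}$ in \S\ref{sec:networks}, and pass to closed
3-manifolds in \S\ref{sec:closed}. The field theory is constructed in
\S\ref{sec:tqft}, its partition function is identified in
\S\ref{sec:partition}, and it is extended to the circle in
\S\ref{sec:circles}.

\section{Background and Notation}\label{sec:background}
This section collects the facts about derived categories and cobordisms
that we need. A reader who prefers algebraic geometry may take all
complex manifolds to be smooth projective varieties.

\subsection{Periodic Derived Categories}
All functors between complexes of sheaves are derived.

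\begin{defn}
  If $Y$ is a compact complex manifold, $\D(Y)$ is the category whose
  objects are the complexes of $\OO_{Y}$-modules with bounded coherent
  cohomology, with
  \[ \Hom(E,F) := \bigoplus_{k\in\ZZ}\Ext^{2k}(E,F). \]
  Elements of the $k$th summand have \emph{degree} $k$. The
  \emph{leading term} of a morphism is its non-zero component of lowest
  degree.
\end{defn}

These Hom spaces are finite-dimensional. The tensor product makes
$\D(Y)$ a symmetric monoidal category with unit $\one = \OO_{Y}$, in
which every object $F$ has a dual $F^{\vee}$ and $F[2]\cong F$. Taking
cohomology identifies $\D(*)$ with $\sVect$. The algebra
$R = \End_{\D(X)}(\one)$ is commutative, local, and finite-dimensional,
so its units have roots of all orders.

\begin{lemma}\label{lem:leading}
  A morphism in $\D(Y)$ whose leading term is invertible is invertible.
\end{lemma}
\begin{proof}
  If $f_{0}$ is the leading term of $f$, then $f_{0}^{-1}f-\id$ has
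  components only in positive degrees, so it is nilpotent.
\end{proof}

\subsection{Serre Duality in Families}
We work over an auxiliary compact complex manifold $B$, the
\emph{base}. Theorem~\ref{thm:main} is the case $B = *$, but the general
case will give us the kernels of Theorem~\ref{thm:extended}. We write
$p \colon X\times B\to B$ for the projection, and omit pullback from $X$
from the notation. In particular, $\D(X\times B)$ is $R$-linear. The
unit and counit of $p^{*}\dashv p_{*}$ are denoted
\[ u_{E}\colon E\to p_{*}p^{*}E, \qquad s_{F}\colon p^{*}p_{*}F\to F. \]

Since $\omega^{n}$ trivializes the canonical bundle, $\int$ is a Serre
trace $R\Gamma(X,\OO_{X})\to\CC$ of degree $-n$. By relative duality
\cite{RRV} we therefore also have an adjunction $p_{*}\dashv p^{*}$,
with unit and counit
\[ t_{F}\colon F\to p^{*}p_{*}F, \qquad
   v_{E} = \textstyle\int\otimes\,\id \colon
   p_{*}p^{*}E \cong R\Gamma(X,\OO_{X})\otimes E \to E. \]
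The functor $p_{*}$ satisfies base change along maps $B'\to B$ and the
projection formula. All four transformations are compatible with these
isomorphisms.

\subsection{Cobordisms}
A \emph{$p_{1}$-structure} is a trivialization of the first Pontryagin
class of the stable tangent bundle. We use the following facts from
\cite[Appendix B]{BHMV}, which are consequences of obstruction theory
and the signature theorem.
\begin{itemize}
\item On a compact connected oriented 3-manifold, the homotopy classes
  of $p_{1}$-structures extending a given one on the boundary form a
  $\ZZ$-torsor.
\item A $p_{1}$-structure extends uniquely up to homotopy over a
  4-dimensional handle of index 1 or 2. Thus surgery on a pair of points
  or on a framed knot produces a new manifold with $p_{1}$-structure.
\item If $M=\partial W$ there is a relative Pontryagin number
  $p_{1}(W,M)$, and $\sigma(M) := 3\sign W - p_{1}(W,M)$ is independent
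  of $W$. It is additive under disjoint union and is unchanged by
  surgery on a pair of points.
\end{itemize}

\emph{Ribbon graphs} are as in \cite{Tur}. They consist of oriented
framed edges, possibly closed, and of coupons, each with a bottom and a
top side. To \emph{label} a graph by $\D(X\times B)$ is to give an
object for each edge and a morphism $F_{\mathrm{bot}}\to
F_{\mathrm{top}}$ for each coupon. Here $F_{\mathrm{bot}}$ and
$F_{\mathrm{top}}$ are the tensor products of the labels on the two
sides, with duals for edges pointing down.

\begin{defn}
  An object of $\Cob_{3}(X;B)$ is a closed oriented surface with
  $p_{1}$-structure and finitely many marked points, each with a tangent
  direction, a sign, and a label in $\D(X\times B)$. A morphism is an
  oriented cobordism with $p_{1}$-structure, containing a labelled
  ribbon graph that ends at the marked points. Morphisms are taken up to
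  diffeomorphism and homotopy relative to the boundary. We put
  $\Cob_{3}(X) := \Cob_{3}(X;*)$.
\end{defn}

\section{The Enveloping Algebra of the Tangent Bundle}\label{sec:U}
Here we recall the Lie algebra structure on $\g := T_{X}[-1]$ and find
the integrals of its enveloping algebra. We often write identities
between morphisms using elements, with $x$ in $\g$ and $a,b$ in $U$.

For $F\in\D(X\times B)$, the sequence of first-order jets along $X$
defines the Atiyah class $\alpha_{F}\colon\g\otimes F\to F$, of degree
0. It is compatible with base change, and it vanishes when
$F = p^{*}E$.

\begin{thm}[\cite{Kap,Mar,RW}]\label{thm:atiyah}
  The Atiyah class is natural for all morphisms in $\D(X\times B)$ and
  satisfies the Leibniz rule on tensor products. The map $\alpha_{\g}$
  is a Lie bracket, and each $\alpha_{F}$ is an action of the Lie
  algebra $\g$.
\end{thm}

Thus every object is a $\g$-module and \emph{every} morphism is
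equivariant. In particular, $\omega$ is an invariant non-degenerate
symmetric pairing $\g\otimes\g\to\one$ of degree $-1$. We write
$\gamma\colon\one\to\g\otimes\g$ for its inverse, which has degree 1.
The dimension of $\g$ is $\omega\circ\gamma = -2n$.

We have $\Sym^{k}\g = \bigwedge^{k}T_{X}[-k]$, which vanishes for
$k>2n$. The Poincar\'e--Birkhoff--Witt theorem holds in
$\mathbb{Q}$-linear tensor categories \cite[\S1.3.7]{DM}, so
symmetrization identifies $U = \bigoplus_{k}\Sym^{k}\g$ with the
enveloping algebra of $\g$. Its coproduct $\Delta$, counit
$\varepsilon$, and antipode $S$ are those of the symmetric algebra. Its
product is that of the symmetric algebra plus terms of lower order. The
algebra $U$ acts on every object, and by the Leibniz rule
$\alpha_{U}(x\otimes a) = xa-ax$. It follows that every morphism
$\one\to U$ is central, and that every morphism $\one\to U\otimes U$
commutes with $\Delta(a)$. We write $C\colon\one\to U$ for the Casimir
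element, obtained by multiplying the two factors of $\gamma$.

\begin{defn}
  Let $P\in\D(X\times X)$ be the structure sheaf of the diagonal, where
  the second factor is regarded as the base. Let
  $q\colon X\times X\to X$ be the projection to the first factor.
\end{defn}

\begin{thm}[\cite{Mar,Ram,RW}]\label{thm:hkr}
  The algebra map $U\to q_{*}\sEnd(P)$ given by the action on $P$ is an
  isomorphism.
\end{thm}
\begin{proof}
  This can be checked on cohomology sheaves. The Atiyah class identifies
  $T_{X}$ with the normal bundle $\sExt^{1}(P,P)$, and the Koszul
  resolution shows that $\sExt^{*}(P,P)$ is the exterior algebra on it.
\end{proof}

\begin{defn}
  Let $\mu\colon U\to\one$ be zero on $\Sym^{k}\g$ for $k<2n$. On
  $\Sym^{2n}\g$ let it be the sum over all ways of contracting the $2n$
  factors in pairs using $\omega$. This top component is a non-zero
  multiple of $\omega^{n}$, so it is an isomorphism of degree $-n$.
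\end{defn}

\begin{lemma}\label{lem:integral}\
  \begin{enumerate}[(i)]
  \item We have $(\id\otimes\mu)\Delta(a) = \mu(a)1$,
    $\mu(Sa) = \mu(a)$, and $\mu(ab) = \mu(ba)$.
  \item The pairing $\mu(ab)$ on $U$ is non-degenerate. Hence there is a
    unique $\Lambda\colon\one\to U$ with
    $\mu(a\Lambda) = \varepsilon(a)$. It has degree $n$.
  \item If $\Lambda'\colon\one\to U$ satisfies $x\Lambda' = 0$, then
    $\Lambda' = \mu(\Lambda')\Lambda$.
  \item The copairing $\Delta(\Lambda)\colon\one\to U\otimes U$ is
    non-degenerate.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first two identities in (i) hold because $\Delta$ is graded and
  $S = (-1)^{k}$ on $\Sym^{k}\g$. Since $\mu$ is equivariant we have
  $\mu(xa) = \mu(ax)$, and iterating gives the third.

  The pairing in (ii) vanishes on $\Sym^{i}\g\otimes\Sym^{j}\g$ if
  $i+j<2n$, and is the perfect wedge pairing if $i+j=2n$. Its matrix is
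  therefore triangular with invertible diagonal entries. In (iii) we
  have $a\Lambda' = \varepsilon(a)\Lambda'$, so
  $\mu(a\Lambda') = \mu(\Lambda')\mu(a\Lambda)$ and we can apply (ii).

  Finally $\mu(\Lambda) = 1$, so the top component of $\Lambda$ is an
  isomorphism. The component of $\Delta(\Lambda)$ in
  $\Sym^{i}\g\otimes\Sym^{j}\g$ is thus non-degenerate if $i+j=2n$, and
  it is zero if $i+j>2n$. This gives (iv).
\end{proof}

\section{The Integral and Serre Duality}\label{sec:serre}
We now prove the geometric statement on which the gluing law rests.

\begin{propn}\label{propn:serre}
  The trace $\int$ can be rescaled by a non-zero complex number so that,
  for every base $B$ and every $F\in\D(X\times B)$, the element
  $\Lambda$ acts on $F$ as the composite
  \[ F\xrightarrow{t_{F}}p^{*}p_{*}F\xrightarrow{s_{F}}F. \]
\end{propn}

We first reduce to a single object. By an \emph{operation} we mean a
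natural endomorphism $\theta$ of the identity functor of
$\D(X\times B)$, given for every $B$, that is compatible with base
change and satisfies $\theta_{F\otimes p^{*}E} = \theta_{F}\otimes\id$.
Both $s_{F}t_{F}$ and the action of $\Lambda$ are operations.

\begin{lemma}\label{lem:operation}
  An operation $\theta$ is determined by $\theta_{P}$.
\end{lemma}
\begin{proof}
  Given $F\in\D(X\times B)$, put $B' = X\times B$ and regard $F$ as an
  object on this new base. Let $G = P\otimes p^{*}F$ on $X\times B'$,
  and let $q\colon X\times B'\to X\times B$ forget the middle factor.
  Then $q_{*}G\cong F$, and $\theta_{G}$ is determined by $\theta_{P}$.
  If $e\colon q^{*}q_{*}G\to G$ is the counit, we have
  \[ e\circ q^{*}(\theta_{q_{*}G}) = e\circ\theta_{q^{*}q_{*}G}
     = \theta_{G}\circ e. \]
  By adjunction this means that $\theta_{q_{*}G} = q_{*}\theta_{G}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propn:serre}]
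  By Lemma~\ref{lem:operation} we may take $F = P$. By
  Theorem~\ref{thm:hkr}, $s_{P}t_{P}$ is the action of a unique
  $\Lambda'\colon\one\to U$ of degree $n$. The Atiyah class of
  $p^{*}p_{*}P$ vanishes, so naturality gives
  $\alpha_{P}\circ(\id\otimes s_{P}) = 0$. Hence $x\Lambda'$ acts on $P$
  by zero, and so $x\Lambda' = 0$. By Lemma~\ref{lem:integral} we get
  $\Lambda' = c\Lambda$ with $c\in R$ of degree 0, i.e.\ $c\in\CC$.
  Multiplying $\int$ by $c$ divides $t$ by $c$, so it only remains to
  see that $c\neq0$.

  We have $p^{*}p_{*}P = \OO_{X\times X}$, and $s_{P}$ is restriction to
  the diagonal. The map $t_{P}$ is non-zero, as it is adjoint to the
  identity of $p_{*}P$. The Koszul resolution shows that
  $\sExt^{i}(P,\OO) = 0$ for $i\neq2n$, so $t_{P}$ is a non-zero section
  of $\sExt^{2n}(P,\OO)$. It also shows that $s_{P}$ maps this sheaf
  isomorphically to $\sExt^{2n}(P,P)$. Thus $s_{P}t_{P}\neq0$.
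\end{proof}

From now on $\int$ is normalized as in Proposition~\ref{propn:serre}.

\section{Invariants of Networks}\label{sec:networks}
In this section we evaluate ribbon graphs in $S^{3}$ in which some of
the edges are surgery curves, or pieces of surgery curves. We then show
that the result is invariant under handle slides.

We first recall the Kontsevich integral for graphs. Consider formal
series of chord diagrams on abstract graphs made of oriented edges and
coupons. We impose the four-term relation and the \emph{coupon
relation}: a chord end summed over the edges at the bottom of a coupon
equals the same end summed over the edges at the top, with a sign for
edges pointing down. These series are the morphisms of a symmetric
monoidal category with duals, and the chord is an infinitesimal braiding
on it. A Drinfeld associator, which we fix, deforms it into a ribbon
category with the same objects, morphisms, and tensor product
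\cite[Theorem XX.6.1]{Kas}. Evaluating a ribbon graph $\Gamma$ in this
ribbon category \cite[Theorem I.2.5]{Tur} gives an isotopy invariant
$\KI(\Gamma)$, a series of chord diagrams on $\Gamma$. For tangles this
is the invariant of \cite{LM}.

We also write $\gamma$ for a chord between two strands and $C$ for a
chord on one strand. The Kontsevich integral of the zero-framed unknot,
opened to a series on one strand, is denoted $\nu$; it has no term with
one chord, and $S\nu=\nu$. The following properties are part of the
construction.
\begin{enumerate}[(K1)]
\item $\KI$ respects composition and juxtaposition of graphs with
  bracketed ends. Its term without chords is 1. A coupon, with its ends
  bracketed from the left, contributes no chords.
\item A full twist of two strands gives $e^{\pm\gamma}$, and a change of
  framing gives $e^{\pm C/2}$. Reversing a closed edge applies $S$.
\item The ribbon structure is given by the same formulas for all
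  objects. Parallel strands may therefore be treated as one strand,
  whose chord ends are distributed by $\Delta$. The quantum trace of an
  endomorphism $f$ of any object is the ordinary trace of $\nu f$.
\end{enumerate}

Putting a copy of $\gamma$ on every chord and multiplying along the
strands sends series on $m$ strands to $\Hom(\one,U^{\otimes m})$. Only
finitely many terms survive, since each chord raises the degree by one.
We use the same notation for a series and its image.

\begin{lemma}\label{lem:units}
  The elements $u_{\pm} := \mu(\nu^{2}e^{\pm C/2})$ are units in $R$.
\end{lemma}
\begin{proof}
  The component of degree 0 is a constant function, so we may compute it
  on a coordinate ball. There $\g$ is abelian, so $\nu = 1$ and $U$ is
  the symmetric algebra. We get $(\pm1/2)^{n}\mu(C^{n})/n!$, which is
  non-zero because $C$ is a non-degenerate bivector.
\end{proof}

\begin{defn}\label{defn:constants}
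  Fix $\eta,\kappa\in R$ with $\eta^{2}u_{+}u_{-} = 1$ and
  $\kappa^{3} = \eta u_{+}$. Then $\eta u_{\pm} = \kappa^{\pm3}$.
\end{defn}

\begin{defn}
  A \emph{network} over the base $B$ is a ribbon graph whose edges are
  coloured blue or red, with the following structure:
  \begin{enumerate}[(1)]
  \item Each blue edge is labelled by an object of $\D(X\times B)$.
  \item Each red edge is either a circle, or an arc whose two ends lie
    next to each other on the same side of one coupon.
  \item A coupon with $k$ red arcs is labelled by a morphism
    \[ p^{*}E\otimes U^{\otimes k}\otimes F_{\mathrm{bot}} \to
       F_{\mathrm{top}}\otimes p^{*}E'. \]
    Here $F_{\mathrm{bot}}$ and $F_{\mathrm{top}}$ are formed from the
    blue edges, and $E,E'\in\D(B)$ are the \emph{input} and
    \emph{output} of the coupon.
  \end{enumerate}
  The input $E_{\Gamma}$ and output $E'_{\Gamma}$ of a network $\Gamma$
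  are the tensor products of those of its coupons. A labelled ribbon
  graph is a blue network with all inputs and outputs equal to $\one$.
\end{defn}

\begin{defn}
  The \emph{weight} of a chord diagram on a closed network $\Gamma$ is
  the morphism $p^{*}E_{\Gamma}\to p^{*}E'_{\Gamma}$ obtained as
  follows. Put a copy of $\gamma$ on each chord. On a blue edge, let the
  chord ends act by $\alpha$. On a red edge, multiply them to an element
  $a$ of $U$. If the edge is an arc, feed $a$ to its coupon; if it is a
  circle, apply $\eta\mu(\nu a)$. Then contract everything in the
  symmetric monoidal category $\D(X\times B)$. For a network $\Gamma$ in
  $S^{3}$, we write $[\Gamma]$ for the weight of $\KI(\Gamma)$.
\end{defn}

This is well defined. The starting point on a red circle is irrelevant
by Lemma~\ref{lem:integral}(i), and the four-term relation holds because
$\gamma$ is invariant. The coupon relation says that the label of the
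coupon is equivariant, since the two ends of a red arc give the adjoint
action on $U$ and $\g$ acts by zero on $p^{*}E$. The sum is finite for
degree reasons. By (K2) and Lemma~\ref{lem:integral}(i), $[\Gamma]$ does
not depend on the orientations of the red circles. The same definition
applies to tangles with $m$ open red strands, and then gives an element
of $\Hom(\one,U^{\otimes m})$.

\begin{lemma}\label{lem:moves}
  The following moves do not change $[\Gamma]$.
  \begin{enumerate}[(i)]
  \item (Fusing.) In a bunch of parallel blue strands, insert two
    identity coupons joined by one edge, which is labelled by the tensor
    product.
  \item (Breaking.) Suppose two oppositely oriented strands of one red
    circle run side by side. Cut them, attach the lower ends to a coupon
    labelled $\id_{U}$, and attach the upper ends to a coupon labelled
    $a\otimes b\mapsto\eta\mu(\nu ab)$. Join the first coupon to the
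    second by a blue edge labelled $U$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Compute both sides from the same diagram, with the relevant strands
  bracketed together. By (K1) the inserted piece carries no chords, and
  the weights then agree term by term.
\end{proof}

\begin{propn}\label{propn:slide}
  Sliding any edge over a red circle does not change $[\Gamma]$.
\end{propn}

We follow the argument of \cite{LMMO}, starting with a computation in
the ribbon category of chord diagrams. Let $V$ and $Q$ be two strands.
The cap and cup for $V$, together with associators, give morphisms
\[ \beta\colon V^{\vee}\otimes(V\otimes Q)\to Q,\qquad
   \beta'\colon Q\to V^{\vee}\otimes(V\otimes Q). \]
Moving all chord ends off $V^{\vee}$, we can write $\beta$ as a series
$c$ on the strands $V\otimes Q$ followed by a chordless cap. Likewise
$\beta'$ is a chordless cup followed by a series $c'$.

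\begin{lemma}\label{lem:cc}
  In $\Hom(\one,U\otimes U)$ we have $(1\otimes\nu)cc' = \Delta(\nu)$.
\end{lemma}
\begin{proof}
  Let $f$ be a coupon from $V\otimes Q$ to itself. Then
  $\beta(\id\otimes f)\beta'$ is the partial quantum trace of $f$, so it
  has the same quantum trace as $f$. By (K3) this says
  \[ \tr\bigl((1\otimes\nu)cfc'\bigr) = \tr\bigl(\Delta(\nu)f\bigr). \]
  This is an identity on the graph with one coupon and two loops. Series
  on this graph are the same as series on two strands, because there the
  coupon relation follows from the four-term relation. Hence
  $c'(1\otimes\nu)c = \Delta(\nu)$. Now $c$ is invertible and commutes
  with both $1\otimes\nu$ and $\Delta(\nu)$, so conjugating by $c$ gives
  the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propn:slide}]
  Call the edge $V$ and the circle $Q$. After an isotopy, and reversing
  $Q$ if necessary, they pass side by side through a small box, with $V$
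  pointing down and $Q$ up, and the band for the slide is the short flat
  one in this box. Compute $\KI(\Gamma)$ from a diagram in which these
  two strands are bracketed together. In each term, let $a$ be the
  product of the chord ends on $Q$, starting and ending at the box. The
  circle then contributes $\eta\mu(\nu a)$.

  The slide replaces $Q$ by the parallel strands $V\otimes Q$, and the
  contents of the box by $\beta'\beta$. By (K3) this replaces $a$ by
  $c\,\Delta(a)\,c'$, where the first tensor factor is inserted in the
  edge $V$ and the second lies on the circle. Since $c'$ commutes with
  $\Delta(a)$, Lemmas~\ref{lem:cc} and~\ref{lem:integral}(i) give
  \[ \eta(\id\otimes\mu)\bigl((1\otimes\nu)\,c\,\Delta(a)\,c'\bigr)
     = \eta(\id\otimes\mu)\Delta(\nu a) = \eta\mu(\nu a)1. \]
  Thus the weight of each term is unchanged.
\end{proof}

\begin{propn}\label{propn:encircle}
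  A zero-framed red meridian around a strand acts on that strand as
  $\eta^{-1}\Lambda$.
\end{propn}
\begin{proof}
  It acts by some $\Lambda'\colon\one\to U$. Sliding a second strand
  over the meridian introduces a full twist between the two strands.
  Proposition~\ref{propn:slide} applies equally to tangles, so
  $(e^{\gamma}-1)(\Lambda'\otimes1) = 0$. As $\gamma$ is nilpotent,
  $e^{\gamma}-1$ is a unit times $\gamma$, and so
  $\gamma(\Lambda'\otimes1) = 0$. Project the second factor to $\g$ and
  use that $\gamma$ is non-degenerate to get $x\Lambda' = 0$. Hence
  $\Lambda' = \mu(\Lambda')\Lambda$.

  Closing the strand to a red circle gives the zero-framed Hopf link.
  Its value is $\eta\mu(\nu^{2}\Lambda') = \eta\mu(\Lambda')$, since
  $\varepsilon(\nu) = 1$. The split union of this link with a
  $(+1)$-framed unknot is related by handle slides to the unlink with
  framings $+1,+1,-1$. A $(\pm1)$-framed red unknot has value
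  $\kappa^{\pm3}$, so the Hopf link has value 1 and
  $\mu(\Lambda') = \eta^{-1}$.
\end{proof}

\section{Invariants of Closed 3-Manifolds}\label{sec:closed}
We can now define invariants of networks in closed 3-manifolds and
determine how they change under surgery. To absorb the factor $\eta$ in
Proposition~\ref{propn:encircle}, put
\[ t'_{F} := t_{F}\circ\eta^{-1}, \qquad
   v'_{E} := v_{E}\circ p_{*}(\eta). \]
Multiplication by $\eta$ is a natural automorphism of the identity of
$\D(X\times B)$, so these are again the unit and counit of an adjunction
$p_{*}\dashv p^{*}$. For $f\colon p^{*}E\to p^{*}E'$ we define
\[ \Int(f) := v'_{E'}\circ p_{*}f\circ u_{E}\colon E\to E'. \]
By the projection formula, $\Int$ commutes with composing and tensoring
with morphisms from $\D(B)$, and hence with partial traces over objects
of $\D(B)$. For $a\colon p^{*}E\to F$ and $b\colon F\to p^{*}E'$ the
triangle identities give
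\begin{equation}\label{eq:int}
  \Int(t'_{F}a) = p_{*}a\circ u_{E},\qquad
  \Int(bs_{F}) = v'_{E'}\circ p_{*}b.
\end{equation}

\begin{defn}
  Let $M$ be a closed connected 3-manifold with $p_{1}$-structure,
  containing a network $\Gamma$. Present $M$ by surgery on a framed link
  $L\subset S^{3}$, so that $M$ bounds the 4-manifold $W_{L}$, and move
  $\Gamma$ into the complement of $L$. Colouring $L$ red, we set
  \[ \tau(M,\Gamma) := \kappa^{-p_{1}(W_{L},M)}[L\cup\Gamma], \qquad
     \langle M,\Gamma\rangle := \Int(\tau(M,\Gamma))\colon
     E_{\Gamma}\to E'_{\Gamma}. \]
  If $M$ is not connected, $\langle M,\Gamma\rangle$ is the tensor
  product in $\D(B)$ of the values of its components. We often omit
  $\Gamma$ from the notation.
\end{defn}

\begin{propn}\label{propn:surgery}
  The morphism $\langle M,\Gamma\rangle$ is independent of the
  presentation. It is unchanged if we perform surgery on a red circle of
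  $\Gamma$ and delete that circle.
\end{propn}
\begin{proof}
  By Kirby's theorem, in its version for graphs \cite[\S II.3]{Tur}, two
  presentations are related by isotopies, slides of edges of
  $L\cup\Gamma$ over components of $L$, and insertions or deletions of
  split $(\pm1)$-framed unknots. Slides change neither $W_{L}$ nor, by
  Proposition~\ref{propn:slide}, the weight. An insertion multiplies the
  weight by $\kappa^{\pm3}$ and adds $\pm3$ to $p_{1}(W_{L},M)$.

  For the second claim, add the red circle to $L$. The network in
  $S^{3}$ stays the same. So does the relative Pontryagin number,
  because the $p_{1}$-structure extends over the new handle.
\end{proof}

\begin{defn}
  The \emph{source} for $F$ is the coupon labelled $s_{F}$. It has one
  outgoing edge labelled $F$, and input $p_{*}F$. The \emph{sink} for $F$
  is the coupon labelled $t'_{F}$. It has one incoming edge labelled $F$,
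  and output $p_{*}F$.
\end{defn}

\begin{propn}\label{propn:sphere}
  Suppose a 2-sphere in $M$ meets the network transversally in a single
  point, on a blue edge labelled $F$. Let $M'$ be obtained by cutting
  along the sphere and attaching two balls, which contain the sink and
  the source for $F$. Give $M'$ a $p_{1}$-structure from which that of
  $M$ arises by surgery. Then
  \[ \langle M\rangle = \tr_{p_{*}F}\langle M'\rangle, \]
  where the partial trace feeds the output of the sink to the input of
  the source.
\end{propn}
\begin{proof}
  We may assume $M$ is connected. Suppose first that the sphere does not
  separate. Choose a surgery presentation of $M'$ in which the sink lies
  directly below the source. We get a presentation of $M$ by replacing
  these two coupons by a single strand with a zero-framed meridian
  around it. This changes neither $\sigma$ nor the signature of $W_{L}$,
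  so the power of $\kappa$ is the same. By
  Propositions~\ref{propn:encircle} and~\ref{propn:serre} the meridian
  acts on $F$ as
  \[ \eta^{-1}\Lambda = s_{F}\circ t'_{F}, \]
  and this is what the partial trace does to the two coupons. Thus
  $\tau(M)$ is the partial trace of $\tau(M')$, and we apply $\Int$.

  Now suppose $M' = M_{1}\amalg M_{2}$, with the sink in $M_{1}$. After
  dualizing, we may assume that the original coupons have only inputs in
  $M_{1}$ and only outputs in $M_{2}$. Then $M$ has a presentation
  consisting of two networks in disjoint balls, joined by the one edge.
  Since $p_{1}(W_{L},M)$ is additive, there are morphisms
  $a\colon p^{*}E\to F$ and $b\colon F\to p^{*}E'$ with
  \[ \tau(M) = ba,\qquad \tau(M_{1}) = t'_{F}a,\qquad
     \tau(M_{2}) = bs_{F}. \]
  By \eqref{eq:int} we get
  $\langle M_{2}\rangle\circ\langle M_{1}\rangle
  = v'_{E'}\circ p_{*}(ba)\circ u_{E} = \langle M\rangle$.
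\end{proof}

\section{The Field Theory}\label{sec:tqft}
In this section we prove the following result, which for $B = *$ is
Theorem~\ref{thm:main}. If $\Sigma\in\Cob_{3}(X;B)$ is connected of
genus $g$, we write
\[ F_{\Sigma} := U^{\otimes g}\otimes F_{1}\otimes\cdots\otimes F_{m}, \]
where the $F_{j}$ are the labels of the marked points, dualized at the
negative ones.

\begin{thm}\label{thm:relative}
  There is a symmetric monoidal functor
  $Z^{B}\colon\Cob_{3}(X;B)\to\D(B)$, compatible with base change, such
  that $Z^{B}(\Sigma) = p_{*}F_{\Sigma}$ for connected $\Sigma$ and
  $Z^{B}(M) = \langle M\rangle$ for closed $M$.
\end{thm}

The proof consists in replacing the cylinder on a connected surface
$\Sigma$ by a pair of handlebodies.

\begin{defn}\label{defn:handlebodies}
  Choose disjoint simple closed curves $c_{1},\ldots,c_{g}$ on $\Sigma$
  that avoid the marked points and have connected complement. Starting
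  from $\Sigma\times[0,1]$ with its vertical blue edges, proceed as
  follows.
  \begin{enumerate}[(1)]
  \item Perform surgery on each $c_{i}\times\{1/2\}$ with the framing
    given by the surface. Let $k_{i}$ be the core of the new solid
    torus, framed so that surgery on it undoes this, and colour it red.
    The middle surface has now become a sphere, which meets each $k_{i}$
    twice and each blue edge once.
  \item Move the two strands of each $k_{i}$ next to each other at the
    sphere, and break $k_{i}$ there as in Lemma~\ref{lem:moves}. Fuse
    the blue edges that cross the sphere into one, labelled
    $F_{\Sigma}$.
  \item Cut along the sphere, and attach balls containing the sink and
    the source.
  \end{enumerate}
  The result is a pair of handlebodies containing networks,
  $H^{-}_{\Sigma}\colon\Sigma\to\emptyset$ with output $p_{*}F_{\Sigma}$
  and $H^{+}_{\Sigma}\colon\emptyset\to\Sigma$ with input
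  $p_{*}F_{\Sigma}$. We give them $p_{1}$-structures such that
  reversing (3) and (1) by surgery returns the product structure on the
  cylinder. This is possible, since an arbitrary choice is off by an
  integer, which we can correct on $H^{+}_{\Sigma}$.
\end{defn}

In each of the two handlebodies, $c_{i}$ bounds a disc that meets the
network in exactly one point, on the red arc coming from $k_{i}$.

\begin{propn}\label{propn:cut}
  Suppose the closed manifold $M$ contains the cylinder on $\Sigma$,
  with its vertical blue edges. Let $M'$ be obtained by replacing this
  cylinder by $H^{-}_{\Sigma}\amalg H^{+}_{\Sigma}$. Then
  $\langle M\rangle = \tr_{p_{*}F_{\Sigma}}\langle M'\rangle$.
\end{propn}
\begin{proof}
  Step (1) does not change the invariant by
  Proposition~\ref{propn:surgery}, and step (2) does not by
  Lemma~\ref{lem:moves}. Step (3) is Proposition~\ref{propn:sphere}.
\end{proof}

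\begin{lemma}\label{lem:double}
  The endomorphism
  $\langle H^{+}_{\Sigma}\cup_{\Sigma}H^{-}_{\Sigma}\rangle$ of
  $p_{*}F_{\Sigma}$ is the identity.
\end{lemma}
\begin{proof}
  Applying Proposition~\ref{propn:cut} to the middle surface shows that
  it is idempotent, so it suffices to prove that it is invertible.

  The two discs bounded by $c_{i}$ form a sphere, which meets the
  network in one point on each of the two red arcs coming from $k_{i}$.
  Cutting along these $g$ spheres and capping off gives $S^{3}$. Our
  manifold is therefore presented by a zero-framed unlink whose $i$th
  component encircles one strand from each of these two arcs. By (K3)
  and Proposition~\ref{propn:encircle}, this component inserts
  $\eta^{-1}\Delta(\Lambda)$ in the two arcs, with an antipode on any
  strand that points down.

  It follows that $\tau = t'\circ\phi\circ s$ for an endomorphism $\phi$
  of $F_{\Sigma}$, and by \eqref{eq:int} the invariant is $p_{*}\phi$.
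  Every remaining chord raises the degree, so the leading term of $\phi$
  comes from the diagram with no further chords. It is a non-zero scalar
  times $\psi_{1}\otimes\cdots\otimes\psi_{g}\otimes\id$. Up to
  antipodes, each $\psi_{i}$ is the composite $U\to U^{\vee}\to U$ given
  by the pairing $\mu(ab)$ and the copairing $\Delta(\Lambda)$. These
  maps are invertible by Lemma~\ref{lem:integral}, so $\phi$ is
  invertible by Lemma~\ref{lem:leading}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
  Make the choices of Definition~\ref{defn:handlebodies} for every
  connected marked surface, independently of the labels. For a general
  $\Sigma$, let $H^{\pm}_{\Sigma}$ be the disjoint union of the
  handlebodies of its components, and let $Z^{B}(\Sigma)$ be the tensor
  product of their objects $p_{*}F$. For a cobordism
  $N\colon\Sigma_{0}\to\Sigma_{1}$ define
  \[ Z^{B}(N) := \langle H^{+}_{\Sigma_{0}}\cup N\cup
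     H^{-}_{\Sigma_{1}}\rangle \colon
     Z^{B}(\Sigma_{0})\to Z^{B}(\Sigma_{1}). \]
  Given also $N'\colon\Sigma_{1}\to\Sigma_{2}$, apply
  Proposition~\ref{propn:cut} to each component of $\Sigma_{1}$ in the
  closed manifold that defines $Z^{B}(N'\circ N)$. This gives the
  partial trace of $Z^{B}(N)\otimes Z^{B}(N')$ over $Z^{B}(\Sigma_{1})$,
  which is $Z^{B}(N')\circ Z^{B}(N)$.

  By definition $Z^{B}$ takes disjoint unions to tensor products. By
  Lemma~\ref{lem:double} it takes cylinders to identities, and hence
  permutations of components to the corresponding symmetries. Every
  ingredient commutes with base change, so $Z^{B}$ does too.
\end{proof}

\begin{remark}\label{rmk:choices}
  Different choices in Definition~\ref{defn:handlebodies} give
  isomorphic functors. Indeed, the same proof applies to the equivalent
  category whose objects are surfaces equipped with such choices, and
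  the cylinders then provide the isomorphism.
\end{remark}

\begin{remark}
  The Dehn twist about $c_{i}$ extends over $H^{-}_{\Sigma}$, where it
  changes the framing of the $i$th red arc by $\pm1$. Up to a power of
  $\kappa$, it therefore acts on $H^{*}(X,U^{\otimes g})$ as
  multiplication by $e^{\pm C/2}$ in the $i$th factor. Here $C$ is a
  non-zero multiple of the Poisson bivector, so this is a unipotent
  operator of infinite order. In Reshetikhin--Turaev theories, by
  contrast, Dehn twists have finite order.
\end{remark}

\section{The Partition Function}\label{sec:partition}
We now compare $Z_{X} := Z^{*}$ with the invariant of \cite{LMO}, whose
definition we recall. Let $\check{\KI}(L)$ be the Kontsevich integral of
a framed link, with one extra copy of $\nu$ on each component. The
operation $\iota_{n}$ turns diagrams on circles into trivalent graphs.
In the form given in \cite{BGRT}, it opens each circle, applies the
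inverse of symmetrization, keeps the terms with exactly $2n$ legs from
each circle, and sums over all ways of pairing these legs. Loops without
vertices are replaced by $-2n$.

Suppose $M$ is obtained by surgery on $L$, and the linking matrix has
$\sigma_{+}$ positive and $\sigma_{-}$ negative eigenvalues. Write
$O_{\pm}$ for the $(\pm1)$-framed unknot. Then
\[ \Omega_{n}(M) = \iota_{n}\check{\KI}(L)\cdot
   \bigl(\iota_{n}\check{\KI}(O_{+})\bigr)^{-\sigma_{+}}
   \bigl(\iota_{n}\check{\KI}(O_{-})\bigr)^{-\sigma_{-}}, \]
modulo graphs with more than $2n$ vertices. The weight system $w_{X}$
evaluates trivalent graphs in the metric Lie algebra $\g$. It vanishes
on graphs with more than $2n$ vertices, as $R$ is zero in degrees above
$n$.

\begin{proof}[Proof of Theorem~\ref{thm:lmo}]
  Evaluation in $\g$ takes the symmetrization of diagrams to that of
  $U$, and a loop to $\dim\g = -2n$. By the definition of $\mu$, it
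  therefore takes $\iota_{n}$ to the application of $\mu$ on every
  circle. The link $L$ has $b_{1}(M)+\sigma_{+}+\sigma_{-}$ components,
  so
  \begin{align*}
    [L] &= \eta^{b_{1}(M)}(\eta u_{+})^{\sigma_{+}}
           (\eta u_{-})^{\sigma_{-}}\,w_{X}(\Omega_{n}(M))\\
        &= \eta^{b_{1}(M)}\kappa^{3\sign W_{L}}\,w_{X}(\Omega_{n}(M)).
  \end{align*}
  Now multiply by $\kappa^{-p_{1}(W_{L},M)}$ and apply
  $\Int = \int\eta\cdot(-)$. The statement about graphs in $S^{3}$ is
  the definition of $\langle S^{3},\Gamma\rangle$, with $L$ empty.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:casson}]
  For $n = 1$ we have $\mu(C) = -2$, and the terms of
  $\nu^{2}e^{\pm C/2}$ with two chords do not depend on the sign. So
  $u_{\pm} = \mp1+a$ for some $a\in H^{2}(X,\OO_{X})$. Hence
  $u_{+}u_{-} = -1$, and we may take $\eta = -i$.

  By \cite{LMMO,BH}, the coefficient of the theta graph in
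  $\Omega_{1}(M)$ is $(-1)^{b_{1}(M)}\lambda(M)/2$. Since $\int$ vanishes
  on constants, Theorem~\ref{thm:lmo} gives
  $Z_{X}(M) = c\,i^{1+b_{1}(M)}\lambda(M)$ with $c$ independent of $M$.
  The product structure on $S^{2}\times S^{1}$ has $\sigma = 0$, and by
  Theorem~\ref{thm:main} its invariant is the superdimension of
  $Z_{X}(S^{2})$, which is $\chi(\OO_{X}) = 2$. As
  $\lambda(S^{2}\times S^{1}) = -1/12$, we find $c = 24$.
\end{proof}

\begin{remark}
  The 3-torus provides an independent check. It has $\lambda = 1$, so
  the formula gives 24. This is indeed the superdimension of
  $H^{*}(X,U)$, which is the Euler characteristic of a K3 surface.
\end{remark}

\section{Gluing along Circles}\label{sec:circles}
In this final section we prove Theorem~\ref{thm:extended}. In a
semisimple theory, one cuts a surface along a circle by summing over the
simple objects. Here we instead integrate over the skyscraper sheaves of
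$X$, which form the family $P$.

Let $\Sigma\in\Cob_{3}(X;B)$ have two additional framed points $x$ and
$y$. Let $\Sigma'$ be obtained by removing discs around them and
attaching a tube, and let $N\colon\Sigma\to\Sigma'$ be the cobordism
given by attaching a 1-handle. Put $B' = X\times B$, with projection
$r\colon B'\to B$. Over $B'$ we label both $x$ and $y$ by $P$, with
opposite signs, and join them by an edge running along the core of the
handle. This gives a morphism
\[ h := Z^{B'}(N)\colon Z^{B'}(\Sigma;P,P^{\vee})\to
   r^{*}Z^{B}(\Sigma'). \]
Both $r$ and $q := \id\times r\colon X\times B'\to X\times B$ are
projections with fibre $X$, so $\int$ gives adjunctions
$r_{*}\dashv r^{*}$ and $q_{*}\dashv q^{*}$. We denote adjoint morphisms
by $(-)^{\flat}$. Both counits are $\int\otimes\,\id$, so
$(p_{*}f)^{\flat} = p_{*}(f^{\flat})$.

\begin{propn}\label{propn:factor}
  The morphism
  $h^{\flat}\colon r_{*}Z^{B'}(\Sigma;P,P^{\vee})\to Z^{B}(\Sigma')$ is
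  an isomorphism.
\end{propn}

For the proof we need two formal properties of $P$.

\begin{lemma}\label{lem:coend}\
  \begin{enumerate}[(i)]
  \item Let $\rho\colon P\otimes P^{\vee}\to q^{*}U^{\vee}$ be the
    transpose of the action of $U$. Then $\rho^{\flat}$ is an
    isomorphism.
  \item For $A\in\D(X\times B)$, put $\Phi(A) := p_{*}(q^{*}A\otimes P)$
    and let $e_{A}\colon p^{*}\Phi(A)\otimes P^{\vee}\to q^{*}A$ be $s$
    followed by evaluation. Then $e_{A}^{\flat}$ is an isomorphism.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Serre duality makes $q_{*}\sEnd(P)$ self-dual, and $\rho^{\flat}$ is
  then the transpose of the isomorphism of Theorem~\ref{thm:hkr}. This
  proves (i). For (ii), composition with $e_{A}^{\flat}$ is the map
  \[ \Hom(A,A')\to\Hom(p^{*}\Phi(A)\otimes P^{\vee},q^{*}A')
     \cong\Hom(\Phi(A),\Phi(A')) \]
  induced by the functor $\Phi$. Since $P$ is the structure sheaf of the
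  diagonal, $\Phi$ is an equivalence. The claim follows from the Yoneda
  lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propn:factor}]
  By the projection formula we may discard the components of $\Sigma$
  that contain neither $x$ nor $y$. By Remark~\ref{rmk:choices} we may
  choose the curves on $\Sigma'$ as we like.

  Suppose first that $\Sigma$ is connected of genus $g$, and write
  $F_{\Sigma} = q^{*}A\otimes P\otimes P^{\vee}$. On $\Sigma'$ we use the
  curves of $\Sigma$ together with the belt circle of the handle, so
  that $F_{\Sigma'} = A\otimes U$. As in the proof of
  Lemma~\ref{lem:double}, the manifold
  $H^{+}_{\Sigma}\cup N\cup H^{-}_{\Sigma'}$ is presented by a
  zero-framed unlink. Its first $g$ components encircle pairs of red
  arcs as before. The last one encircles the edge labelled $P$ and the
  last red arc of $H^{-}_{\Sigma'}$. Hence $h = p_{*}\phi$, and the
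  leading term of $\phi$ is the tensor product of an automorphism of $A$
  with a composite
  \[ P\otimes P^{\vee}\xrightarrow{\rho}q^{*}U^{\vee}
     \xrightarrow{\sim}q^{*}U. \]
  The second map here is given by $\Delta(\Lambda)$, up to antipodes. By
  Lemmas~\ref{lem:coend}(i) and~\ref{lem:leading}, $\phi^{\flat}$ is
  invertible, and hence so is $h^{\flat}$.

  Now suppose $x$ and $y$ lie on different components, with objects
  $q^{*}A_{1}\otimes P$ and $P^{\vee}\otimes q^{*}A_{2}$. On $\Sigma'$ we
  use the curves of both, so that $F_{\Sigma'} = A_{1}\otimes A_{2}$.
  The same presentation gives $\tau = t'\circ\phi\circ(s\otimes s)$,
  where the leading term of $\phi$ is the evaluation of $P$ against
  $P^{\vee}$, followed by an automorphism of $A_{1}\otimes A_{2}$. The
  projection formula identifies the source of $h$ with
  \[ p_{*}\bigl(p^{*}\Phi(A_{1})\otimes P^{\vee}\otimes
     q^{*}A_{2}\bigr). \]
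  By \eqref{eq:int}, $h$ is then $p_{*}(e_{A_{1}}\otimes\id)$ followed by
  that automorphism, plus terms of higher degree. So $h^{\flat}$ is
  invertible by Lemmas~\ref{lem:coend}(ii) and~\ref{lem:leading}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extended}]
  We fix a $p_{1}$-structure on the disc and use its restriction on all
  boundary circles. For $\Sigma\in\Cob_{3}(I,O)$, let $\widehat{\Sigma}$
  be obtained by capping each circle with a disc. We mark the centres,
  positively for outgoing and negatively for incoming circles. Take
  $B = X^{I}\times X^{O}$, label each marked point by the pullback of $P$
  along the corresponding projection $B\to X$, and define
  \[ K(\Sigma) := Z^{B}(\widehat{\Sigma}). \]
  A cobordism with corners $W$ is filled in by solid cylinders, with
  labelled edges as their axes, to give a cobordism $\widehat{W}$. We put
  $K(W) := Z^{B}(\widehat{W})$. By Theorem~\ref{thm:relative} this is a
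  functor. It takes disjoint unions to external products, is compatible
  with permutations, and satisfies (ii).

  We have $P^{\vee}\cong P[-2n]\cong P$. The tensor product of the labels
  is therefore the structure sheaf of the small diagonal in $X\times B$,
  which is a transverse intersection. This gives (iii).

  Next let $\Sigma\in\Cob_{3}(I,J)$ and $\Sigma'\in\Cob_{3}(J,O)$. Attach
  one 1-handle, with its product $p_{1}$-structure, for each element of
  $J$. This gives a cobordism $N$ from
  $\widehat{\Sigma}\amalg\widehat{\Sigma}'$ to the capped-off composite,
  labelled over the base $X^{I}\times X^{J}\times X^{O}$. Its value is
  adjoint, along the projection that forgets $X^{J}$, to a morphism
  \[ K(\Sigma') * K(\Sigma)\to K(\Sigma'\circ\Sigma). \]
  Attaching the handles one at a time, we see from
  Proposition~\ref{propn:factor} that this is an isomorphism.

  To see that it is natural, take a cobordism with corners and attach the
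  handles either before or after it. In both cases the effect, for each
  element of $J$, is to attach one solid cylinder $D^{2}\times[0,3]$ with
  a labelled axis. This is glued along $S^{1}\times[0,1]$ and
  $S^{1}\times[2,3]$ to the two vertical boundary annuli. The two
  composites are thus the same cobordism.

  Finally, each identity in (i) compares two morphisms that are adjoint
  to the value of a single cobordism, namely the one in which all the
  relevant handles are attached at once. They therefore agree.
\end{proof}

\begin{thebibliography}{DGGPR22}

\bibitem[Ban20]{Ban}
P.~Banks, \emph{Extended TQFTs and algebraic geometry}, preprint (2020).

\bibitem[BGRT04]{BGRT}
D.~Bar-Natan, S.~Garoufalidis, L.~Rozansky, and D.~P. Thurston,
\emph{The \AA rhus integral of rational homology 3-spheres III: relation
with the Le--Murakami--Ohtsuki invariant}, Selecta Math. \textbf{10}
(2004).

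\bibitem[BH00]{BH}
A.~Beliakova and N.~Habegger, \emph{The Casson--Walker--Lescop invariant
as a quantum 3-manifold invariant}, J. Knot Theory Ramifications
\textbf{9} (2000).

\bibitem[BHMV95]{BHMV}
C.~Blanchet, N.~Habegger, G.~Masbaum, and P.~Vogel, \emph{Topological
quantum field theories derived from the Kauffman bracket}, Topology
\textbf{34} (1995).

\bibitem[BCR23]{BCR}
I.~Brunner, N.~Carqueville, and D.~Roggenkamp, \emph{Truncated affine
Rozansky--Witten models as extended TQFTs}, Comm. Math. Phys.
\textbf{400} (2023).

\bibitem[Cal15]{Cal}
D.~Calaque, \emph{Lagrangian structures on mapping stacks and
semi-classical TFTs}, Contemp. Math. \textbf{643} (2015).

\bibitem[CHS25]{CHS}
D.~Calaque, R.~Haugseng, and C.~Scheimbauer, \emph{The AKSZ construction
in derived algebraic geometry as an extended topological field theory},
Mem. Amer. Math. Soc. \textbf{308} (2025), no.~1555.

\bibitem[CLL17]{CLL}
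K.~Chan, N.~C. Leung, and Q.~Li, \emph{BV quantization of the
Rozansky--Witten model}, Comm. Math. Phys. \textbf{355} (2017).

\bibitem[CHM08]{CHM}
D.~Cheptea, K.~Habiro, and G.~Massuyeau, \emph{A functorial LMO invariant
for Lagrangian cobordisms}, Geom. Topol. \textbf{12} (2008).

\bibitem[DM99]{DM}
P.~Deligne and J.~W. Morgan, \emph{Notes on supersymmetry (following
Joseph Bernstein)}, in Quantum fields and strings: a course for
mathematicians, vol.~1, Amer. Math. Soc., 1999.

\bibitem[DGGPR22]{DGGPR}
M.~De~Renzi, A.~M. Gainutdinov, N.~Geer, B.~Patureau-Mirand, and
I.~Runkel, \emph{3-dimensional TQFTs from non-semisimple modular
categories}, Selecta Math. \textbf{28} (2022).

\bibitem[FGK26]{FGK}
J.~Francis, O.~Gwilliam, and R.~Kaipa, \emph{Quantization of Betti
mapping stacks}, arXiv:2611.16137.

\bibitem[FHLT10]{FHLT}
D.~S. Freed, M.~J. Hopkins, J.~Lurie, and C.~Teleman, \emph{Topological
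quantum field theories from compact Lie groups}, in A celebration of the
mathematical legacy of Raoul Bott, Amer. Math. Soc., 2010.

\bibitem[HT99]{HT}
N.~Habegger and G.~Thompson, \emph{The universal perturbative quantum
3-manifold invariant, Rozansky--Witten invariants, and the generalized
Casson invariant}, preprint (1999).

\bibitem[Hau18]{Hau}
R.~Haugseng, \emph{Iterated spans and classical topological field
theories}, Math. Z. \textbf{289} (2018), arXiv:1409.0837.

\bibitem[Hen96]{Hen}
M.~Hennings, \emph{Invariants of links and 3-manifolds obtained from Hopf
algebras}, J. London Math. Soc. \textbf{54} (1996).

\bibitem[Kap99]{Kap}
M.~Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes},
Compositio Math. \textbf{115} (1999).

\bibitem[KRS09]{KRS}
A.~Kapustin, L.~Rozansky, and N.~Saulina, \emph{Three-dimensional
topological field theory and symplectic algebraic geometry I}, Nuclear
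Phys. B \textbf{816} (2009).

\bibitem[Kas95]{Kas}
C.~Kassel, \emph{Quantum groups}, Graduate Texts in Mathematics 155,
Springer, 1995.

\bibitem[KL01]{KL}
T.~Kerler and V.~V. Lyubashenko, \emph{Non-semisimple topological quantum
field theories for 3-manifolds with corners}, Lecture Notes in
Mathematics 1765, Springer, 2001.

\bibitem[Kon99]{Kon}
M.~Kontsevich, \emph{Rozansky--Witten invariants via formal geometry},
Compositio Math. \textbf{115} (1999).

\bibitem[LM96]{LM}
T.~T.~Q. Le and J.~Murakami, \emph{The universal Vassiliev--Kontsevich
invariant for framed oriented links}, Compositio Math. \textbf{102}
(1996).

\bibitem[LMMO99]{LMMO}
T.~T.~Q. Le, H.~Murakami, J.~Murakami, and T.~Ohtsuki, \emph{A
three-manifold invariant via the Kontsevich integral}, Osaka J. Math.
\textbf{36} (1999).

\bibitem[LMO98]{LMO}
T.~T.~Q. Le, J.~Murakami, and T.~Ohtsuki, \emph{On a universal
perturbative invariant of 3-manifolds}, Topology \textbf{37} (1998).

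\bibitem[Les96]{Les}
C.~Lescop, \emph{Global surgery formula for the Casson--Walker
invariant}, Annals of Mathematics Studies 140, Princeton University
Press, 1996.

\bibitem[Mar09]{Mar}
N.~Markarian, \emph{The Atiyah class, Hochschild cohomology and the
Riemann--Roch theorem}, J. London Math. Soc. \textbf{79} (2009).

\bibitem[MO97]{MO}
J.~Murakami and T.~Ohtsuki, \emph{Topological quantum field theory for
the universal quantum invariant}, Comm. Math. Phys. \textbf{188} (1997).

\bibitem[PTVV13]{PTVV}
T.~Pantev, B.~To\"en, M.~Vaqui\'e, and G.~Vezzosi, \emph{Shifted
symplectic structures}, Publ. Math. IH\'ES \textbf{117} (2013).

\bibitem[Ram08]{Ram}
A.~C. Ramadoss, \emph{The big Chern classes and the Chern character},
Internat. J. Math. \textbf{19} (2008).

\bibitem[RRV71]{RRV}
J.-P. Ramis, G.~Ruget, and J.-L. Verdier, \emph{Dualit\'e relative en
g\'eom\'etrie analytique complexe}, Invent. Math. \textbf{13} (1971).

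\bibitem[Rob01]{Rob}
J.~Roberts, \emph{Rozansky--Witten theory}, preprint (2001).

\bibitem[RW10]{RW}
J.~Roberts and S.~Willerton, \emph{On the Rozansky--Witten weight
systems}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem[RW97]{RozW}
L.~Rozansky and E.~Witten, \emph{Hyper-K\"ahler geometry and invariants
of three-manifolds}, Selecta Math. \textbf{3} (1997).

\bibitem[Saw01]{Saw}
J.~Sawon, \emph{Topological quantum field theory and hyperk\"ahler
geometry}, Turkish J. Math. \textbf{25} (2001).

\bibitem[Tur94]{Tur}
V.~G. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de
Gruyter, 1994.

\end{thebibliography}

\end{document}
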